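\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sep}{\mathrm{sep}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Places of trace zero in genus two]{Places of Frobenius trace
zero for genus two curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

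\begin{abstract}
We show that a semistable curve of genus two over a global function
field of odd characteristic, whose Jacobian has no extra
endomorphisms, has Frobenius trace zero at infinitely many places as
soon as its singular fibres satisfy a parity condition. The hypotheses
hold for a positive proportion of the genus two curves over a rational
function field. For these curves this settles the qualitative
Lang--Trotter problem for trace zero. The proof applies Hilbert
reciprocity to Borcherds products vanishing on Humbert surfaces. We
work out the local terms for a class of pencils, and we describe the
cases that the method does not reach.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a global field, and let $a_v$ be
its trace of Frobenius at a place $v$ of good reduction. The
heuristics of Lang and Trotter~\cite{lt} suggest that $a_v=0$
infinitely often when nothing obstructs this; see~\cite{cdss} for
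higher dimensions and Katz~\cite{katz} for elliptic curves over
function fields. Elkies~\cite{e1,e2} proved that an elliptic curve
over a real number field has infinitely many supersingular primes,
which gives the prediction for elliptic curves over $\Q$. His argument
has since been carried to abelian varieties parametrized by Shimura
curves~\cite{bg,lmpt,chen}. We have found no corresponding result in
the literature for an abelian surface with geometric endomorphism ring
$\Z$. Here we prove one over function fields.

Throughout, $K$ is the function field of a curve over a finite field
$k$ of odd characteristic $p$, and $X$ is a curve of genus two over
$K$ with Jacobian $A$. We call $X$ \emph{semistable up to twist} if,
for every place $v$, some quadratic twist of $X$ over $K_v$ has stable
reduction. A node of the stable fibre has \emph{thickness} $b$ if its
local equation is $xy=u^b$, with $u$ a uniformizer. We call $v$
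\emph{reflecting} if the geometric stable fibre consists of two lines
meeting in three nodes, Frobenius fixes exactly one of these nodes,
and that node has odd thickness. Such places will do the work that
real places do for Elkies.

\begin{theorem}\label{main}
Suppose that $X$ is semistable up to twist, that
$\End(A_{\overline K})=\Z$, and that the number of reflecting places
of $X$ is odd. Then $a_v=0$ for infinitely many places $v$ of $K$.
\end{theorem}

Equivalently, infinitely many fibres of $X$ have exactly $\#k_v+1$
points over their residue field $k_v$. No condition is placed on the
smooth fibres, and in particular supersingular fibres are allowed.

\begin{corollary}\label{density}
Among the binary sextic forms $f$ whose coefficients lie in $k[t]$ and
have degree at most $2n$, consider those for which $y^2=f$ is a curve
of genus two with $\End(A_{\overline K})=\Z$ and with $a_v=0$ for
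infinitely many $v$. Their proportion is bounded below by a positive
constant as $n\to\infty$.
\end{corollary}

Section~\ref{humbert} constructs the Siegel modular forms that replace
Elkies's class polynomials, and Section~\ref{local} computes their
local Hilbert symbols. The theorem and its corollary are proved in
Section~\ref{proof}. Section~\ref{examples} compares them with earlier
work and gives examples. We do not settle the problem for every curve
of genus two, and Section~\ref{further} explains what is missing.

\section{Humbert form calculations}\label{humbert}

Let $B$ be a principally polarized abelian surface over a field or a
local Artin ring, and let $L(B)$ be the group of Rosati--symmetric
endomorphisms of $B$ modulo $\Z$. A symmetric endomorphism $\alpha$
satisfies an equation $\alpha^2-s\alpha+n=0$ with $s,n\in\Z$, where
$2s$ is its trace on the Tate module. The discriminant
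$$
Q(\alpha):=s^2-4n
$$
is a positive definite quadratic form on $L(B)$. Since
$Q(\alpha)\equiv s \pmod 2$, its parity is additive in $\alpha$. The
map $\alpha\mapsto\alpha^\circ:=2\alpha-s$ identifies $L(B)$ with a
group of endomorphisms of trace zero, and
$(\alpha^\circ)^2=Q(\alpha)$. For a positive definite lattice $L$, we
write $r(L,D)$ for the number of vectors with $Q=D$.

The group $\Sp_4(\F_2)$ is isomorphic to $S_6$, with transvections
corresponding to transpositions. Let $\sgn$ denote its sign character.

\begin{definition}
A positive integer $D$ is \emph{admissible} if it is squarefree, prime
to $p$, and congruent to $5 \bmod 8$.
\end{definition}

The reason for the congruence is the following.

\begin{lemma}\label{orbits}
Let $B$ be defined over a finite field $\kappa$ of characteristic $p$,
and let $D$ be admissible. Suppose that Frobenius has sign $-1$ on
$B[2]$ and has nonzero trace. Then every orbit of Frobenius on
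$\{\alpha\in L(B_{\overline\kappa}) : Q(\alpha)=D\}/\pm1$ has even
length.
\end{lemma}

\begin{proof}
Let $\varphi$ be the Frobenius automorphism of $\overline\kappa$, and
suppose that $\varphi^d\alpha=\pm\alpha$ in $L(B_{\overline\kappa})$
with $d$ odd.

Assume first that the sign is $+$. Comparing traces shows that
$\varphi^d$ fixes the endomorphism $\alpha$ itself. As
$D\equiv5\pmod 8$, we have $\Z[\alpha]/2=\F_4$. The form
$\langle x,\alpha y\rangle$ is skew-symmetric on the $2$--adic Tate
module, hence alternating. Thus the Weil pairing on $B[2]$ is the
trace of an alternating $\F_4$--bilinear form, and the centralizer of
$\alpha$ in $\Sp_4(\F_2)$ is $\SL_2(\F_4)$. This group is perfect, so
$\sgn(\varphi^d)=1$, contrary to hypothesis.

Hence $\varphi^d\alpha=-\alpha$. The class
$\beta=\sum_{i=0}^{d-1}(-1)^i\varphi^i\alpha$ satisfies
$\varphi\beta=-\beta$. It is a sum of an odd number of vectors with
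$Q$ odd, so $Q(\beta)$ is odd and $\beta^\circ$ is an isogeny. The
Frobenius endomorphism $\pi$ satisfies
$\pi\beta^\circ=-\beta^\circ\pi$. So $\pi$ is conjugate to $-\pi$ and
has trace zero, again contrary to hypothesis.
\end{proof}

We next construct a modular form that detects the vectors with $Q=D$.
For $(\tau_{ij})$ in the Siegel upper half space put
$q_{ij}=e^{2\pi i\tau_{ij}}$, and for $\lambda=(n,r,m)\in\Z^3$ put
$q^\lambda=q_{11}^n q_{12}^r q_{22}^m$. Let $P$ be the set of nonzero
$\lambda$ for which $nx^2+rxy+my^2$ is positive semidefinite, and set
$$
R_D:=\{(n,r,m) : r^2-4nm=D,\ m>0\}.
$$
For admissible $D$, reducing $r^2-4nm=D$ modulo $8$ gives
\begin{equation}\label{allodd}
\lambda\equiv(1,1,1) \pmod 2 \qquad\text{for all }\lambda\in R_D.
\end{equation}

\begin{proposition}\label{product}
Let $D$ be admissible, and let
$$
e:=\sum_{r\in\Z \text{ odd},\ r^2<D}\sigma_1\Bigl(\frac{D-r^2}{4}\Bigr),
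$$
which is an even integer. There is a holomorphic Siegel modular form
$\Psi_D$ for $\Sp_4(\Z)$, of weight $12e$ and trivial character, whose
divisor is the Humbert surface of discriminant $D$ with multiplicity
one. For certain integers $c(i)$ it has the expansion
\begin{equation}\label{expansion}
\Psi_D=q_{11}^{\,e}\prod_{\lambda\in R_D}(1-q^\lambda)
\prod_{\lambda\in P}(1-q^\lambda)^{c(4nm-r^2)}.
\end{equation}
Its image under the Siegel operator is $\Delta^e$, where $\Delta$ is
the discriminant cusp form of weight $12$.
\end{proposition}

\begin{proof}
In the notation of~\cite{ez}, the forms $\phi_{0,1}$ and
$E_4^2E_{4,1}/\Delta$ are weakly holomorphic Jacobi forms
$\sum c(4n-r^2)q^n\zeta^r$ of weight $0$ and index $1$ with integer
coefficients. Their first nonzero coefficients are $c(-1)=1$ and
$c(-4)=1$. Multiplying by powers of $j$ and taking integral linear
combinations, we obtain such a form with $c(-D)=1$ and with $c(i)=0$
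for all other $i<0$.

We apply Borcherds's lifting~\cite{borcherds}, in the form given by
Gritsenko and Nikulin~\cite[Theorem 2.1]{gn} and restated
in~\cite[\S3]{gpy}. It produces a form of weight $c(0)/2$ whose order
along the Humbert surface of discriminant $D'$ is
$\sum_{i\ge1}c(-i^2D')$. Since $D$ is not a square, $c(-r^2)=0$ for
$r\ne0$. The Weyl vector is therefore $(c(0)/24,0,0)$, and the product
has the shape~\eqref{expansion}. The identity for the Weyl vector that
accompanies the theorem reads
$$
c(0)/24=\sum_{n<0,\ r\in\Z}\sigma_1(-n)\,c(4n-r^2)=e.
$$
The Weyl vector is integral, the weight is even, and $c(4n)=0$ for
$n<0$, so the formula for the character shows that it is trivial.
Finally, setting $q_{22}=0$ in~\eqref{expansion} leaves
$q_{11}^e\prod_{n>0}(1-q_{11}^n)^{24e}$.
\end{proof}

The Fourier coefficients of $\Psi_D$ are integers, and one of them is
$1$. By the $q$--expansion principle~\cite[Chapter V]{fc}, $\Psi_D$ is
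a modular form on the moduli stack $\A_2$ over $\Z$, and it does not
vanish identically on the irreducible fibre $\A_2\otimes\F_p$. Given
$B$ over a field $F$ and a generator $\omega$ of
$\bigwedge^2H^0(B,\Omega^1)$, we get a value $\Psi_D(B,\omega)\in F$.
The weight is divisible by $4$. Hence, up to nonzero squares, this
value is unchanged if we replace $B$ by a quadratic twist or multiply
$\omega$ by a scalar whose square lies in $F^*$. We denote it by
$\Psi_D(B)$.

\begin{lemma}\label{multiplicity}
Let $\kappa$ be algebraically closed of characteristic $p$, let $B$ be
a principally polarized abelian surface over $\kappa[[u]]$, and put
$L_n=L(B \bmod u^n)$. For admissible $D$ and an integral generator
$\omega$,
$$
\ord_u\Psi_D(B,\omega)=\sum_{n\ge1}\tfrac12\,r(L_n,D).
$$
In particular, $\Psi_D$ vanishes at a surface $B_0$ over $\kappa$ only
if $L(B_0)$ represents $D$.
\end{lemma}

\begin{proof}
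The polarized special fibre has universal deformation ring
$W(\kappa)[[x_1,x_2,x_3]]$. Let $\alpha\in L_1$ have $Q(\alpha)=D$.
Since $p\nmid 2D$, the eigenspaces of $\alpha^\circ$ split the
Dieudonn\'e module into two orthogonal summands of rank two. A
Lagrangian direct summand is stable under $\alpha$ exactly when it is
a sum of two lines, one in each eigenspace. By Grothendieck--Messing
theory, the locus to which $\alpha$ lifts is therefore formally smooth
of relative dimension two over $W(\kappa)$. It is cut out by a single
equation $f_\alpha=0$.

The stack of pairs $(B,\pm\alpha)$ with $Q(\alpha)=D$ is finite and
unramified over $\A_2$, and we have just seen that it is flat at $p$.
In characteristic zero it maps birationally onto the Humbert surface.
The divisor of $\Psi_D$ is also flat at $p$, so it is the pushforward
of this stack. In the deformation ring, $\Psi_D$ is thus a unit times
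$\prod_{\pm\alpha}f_\alpha$. The order of $f_\alpha$ along $B$ is the
number of $n$ with $\alpha\in L_n$, which gives the formula. For the
last assertion take $B$ constant.
\end{proof}

We will need the sum in Lemma~\ref{multiplicity} to stop at a point
independent of $D$. This is where the characteristic of $K$ is
essential.

\begin{proposition}\label{finite}
Suppose that $\End(A_{\overline K})=\Z$ and that, at some place, a
quadratic twist of $A$ has purely toric reduction. Let $v$ be a place
at which a quadratic twist of $A$ has good reduction, and let $B$ be
the resulting abelian scheme over $\overline{k}_v[[u]]$. Then
$L_n\subset pL_1$ for all large $n$.
\end{proposition}

\begin{proof}
Because of the toric place, $A$ is ordinary. Let $T$ be its $p$--adic
Tate module, which has rank two. We first show that
$\Sym^2T\otimes\Q_p$ is an irreducible Galois module.

Let $\ell\ne p$. By Zarhin's theorem~\cite{z1}, the identity component
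of the $\ell$--adic monodromy group of $A$ is reductive with scalar
centralizer. Its derived group, which is the geometric monodromy
group, is then either $\Sp_4$ or $\SL_2$ acting through $\Sym^3$.
Inertia at the toric place contains an element $\gamma\ne1$ with
$(\gamma-1)^2=0$, which excludes the second case. The identity
component of the geometric monodromy group is the same for the
overconvergent $F$--isocrystal of $A$ as for its $\ell$--adic
companions~\cite{da1}. By D'Addezio's parabolicity
theorem~\cite[Theorem 1.1.1]{da2}, the monodromy group of the
underlying convergent isocrystal on the ordinary locus is the
stabilizer of the slope filtration in $\Sp_4$. This stabilizer acts on
the unit root part through all of $\GL_2$. The monodromy group of a
unit root isocrystal is the Zariski closure of the image of the
geometric fundamental group~\cite{crew}. So the Galois image is
Zariski dense in $\GL(T\otimes\Q_p)$, and irreducibility follows.

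Over $K^{\sep}$, the group $A[p^\infty]$ is an extension of
$T\otimes\Q_p/\Z_p$ by $\Hom(T,\mu_{p^\infty})$. By Kummer theory and
the polarization, its class is a Galois equivariant map
$$
\xi\colon\Sym^2T\longrightarrow
\varprojlim_i\,(K^{\sep})^*/(K^{\sep})^{*p^i},
$$
whose target is torsion free. An element of a field that becomes a
$p^i$--th power in a separable extension was one already. Hence the
kernel of $\xi$ does not change when $K^{\sep}$ is replaced by the
separable closure of $K_w$ or of $\overline{k}_w((u))$, for any place
$w$. At the toric place, $\xi$ is given by the multiplicative periods
of $A$, and some of these have nonzero valuation. So $\xi\ne0$, and by
irreducibility $\xi$ is injective.

Now suppose that the proposition fails. By compactness there is a
nonzero $\alpha\in\bigcap_n (L_n\otimes\Z_p)$. Then $\alpha^\circ$ is
a symmetric endomorphism of $B[p^\infty]$ over $\overline{k}_v[[u]]$,
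and it is not a scalar. On the generic fibre, it acts on $T$ by a
matrix $U$ and on the multiplicative part by the transpose of $U$.
There are no nonzero maps $\Q_p/\Z_p\to\mu_{p^\infty}$ over a field of
characteristic $p$, so $U$ is not a scalar. Compatibility with the
extension class gives $\xi(Ux\cdot y-x\cdot Uy)=0$ for all $x,y\in T$.
When $x,y$ is a basis, $Ux\cdot y-x\cdot Uy$ is nonzero in $\Sym^2T$
because $U$ is not a scalar. This contradicts the injectivity of
$\xi$.
\end{proof}

\section{Local symbols of $\Psi_D$}\label{local}

In this section $X$ is semistable up to twist, has at least one
reflecting place, and satisfies $\End(A_{\overline K})=\Z$. Choose
$\delta\in K^*$ so that the Galois group acts on $\sqrt\delta$ through
its sign on $A[2]$. By Lemma~\ref{multiplicity}, $\Psi_D(A)\ne0$ for
admissible $D$, so we may form the quadratic Hilbert symbols
$$
\epsilon_v(D):=(\Psi_D(A),\delta)_v .
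$$
Hilbert reciprocity states that
\begin{equation}\label{reciprocity}
\prod_v\epsilon_v(D)=1.
\end{equation}
A quadratic twist changes neither entry of the symbol modulo squares.
In computing $\epsilon_v(D)$ we may therefore assume that $X$ has
stable reduction at $v$.

\begin{definition}
A statement holds for \emph{sufficiently divisible} $D$ if there is a
squarefree integer $N$, prime to $2p$, such that it holds for every
admissible multiple $D$ of $N$.
\end{definition}

Finitely many such statements hold simultaneously for sufficiently
divisible $D$. We treat good and bad reduction of $A$ separately.

\subsection{Places of good reduction}

\begin{lemma}\label{theta}
Let $L$ be a lattice with a positive definite integer valued quadratic
form. Then $\frac12r(L,D)$ is even for sufficiently divisible $D$.
\end{lemma}

\begin{proof}
We may assume that $L$ has rank $d>0$. The series
$G=\sum_{m\text{ odd}}\frac12r(L,m)q^m$ has integer coefficients and
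is a modular form of weight $d/2$, with character, on some
$\Gamma_0(N)$. Put $\theta=\sum_{n\in\Z}q^{n^2}$. Then $G\theta^d$ has
integral weight and is congruent to $G$ modulo $2$. By
Serre~\cite[\S6]{serre}, a holomorphic form of integral weight with
integer coefficients is annihilated modulo $2$ by the Hecke operator
$T_\ell$ for a positive density of primes $\ell$. Fix such an
$\ell\nmid 2pN$. The $m$--th coefficient of $G$ is then even whenever
$\ell$ divides $m$ exactly once.
\end{proof}

\begin{proposition}\label{good}
If $A$ has good reduction at $v$, then $\epsilon_v(D)=1$ for
sufficiently divisible $D$. If moreover $a_v\ne0$, then
$\epsilon_v(D)=1$ for every admissible $D$.
\end{proposition}

\begin{proof}
The extension $K_v(\sqrt\delta)/K_v$ is unramified. If it is trivial
there is nothing to prove. Otherwise Frobenius has sign $-1$ on
$A[2]$, and Lemma~\ref{multiplicity} gives
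$$
\epsilon_v(D)=(-1)^{\sum_n r(L_n,D)/2}.
$$
By Proposition~\ref{finite}, only finitely many $L_n$ represent an
integer prime to $p$. Applying Lemma~\ref{theta} to these proves the
first assertion. Each $L_n$ is stable under Frobenius, so if
$a_v\ne0$, then each $r(L_n,D)/2$ is even by Lemma~\ref{orbits}.
\end{proof}

\subsection{Places of bad reduction}

We use the theory of degeneration in~\cite[Chapters III--V]{fc}. The
form $\Psi_D$ extends to semiabelian schemes. Its value on a fibre of
toric rank one is given by the Siegel operator, and its value on a
totally degenerate surface is given by its Fourier series.

\begin{proposition}\label{rankone}
If the reduction of $A$ at $v$ has toric rank one, then
$\epsilon_v(D)=1$ for every admissible $D$.
\end{proposition}

\begin{proof}
The special fibre is an extension of an elliptic curve $E$ over $k_v$
by a torus that splits over a quadratic extension. An integral
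generator $\omega$ therefore reduces to $c\,\omega_E\wedge dz/z$, with
$\omega_E$ defined over $k_v$ and $c^2\in k_v^*$. By
Proposition~\ref{product}, $\Psi_D(A,\omega)$ reduces to
$c^{-12e}\Delta(E,\omega_E)^e$. As $e$ is even, this is a nonzero
square, and so $\Psi_D(A)$ is a square in $K_v$.
\end{proof}

For the rest of the section suppose that the reduction at $v$ is
purely toric. Its character group $M$ is the first homology group of
the dual graph of the stable fibre, with an unramified Galois action.
The surface $A$ is uniformized as $\Hom(M,\mathbb{G}_m)/M$ by a Galois
equivariant period map $\lambda\mapsto q^\lambda$ on
$\Lambda:=\Sym^2M$. The valuation $h(\lambda):=v(q^\lambda)$ is the
monodromy pairing, in which each edge is weighted by its thickness. A
basis $x_1,x_2$ of $M$ identifies $nx_1^2+rx_1x_2+mx_2^2\in\Lambda$
with $(n,r,m)$, and then
$$
h(\lambda)=nh_{11}+rh_{12}+mh_{22}
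$$
for a positive definite matrix $(h_{ij})$.

If the dual graph has two loops, we take these as the basis, and
$h_{12}=0$. Otherwise it has two vertices joined by edges
$\gamma_1,\gamma_2,\gamma_3$, of thicknesses $b_1,b_2,b_3$. We then
take $x_i=\gamma_i-\gamma_3$, so that
\begin{equation}\label{gram}
h_{11}=b_1+b_3,\qquad h_{12}=b_3,\qquad h_{22}=b_2+b_3.
\end{equation}
If Frobenius fixes exactly one edge, we call that edge $\gamma_3$, and
then $b_1=b_2$.

Only finitely many $\lambda\in R_D$ have $n<0$. All other
$\lambda\in R_D\cup P$ have $n,m\ge0$ and
$|r|\le2\sqrt{nm}+\sqrt D$, and so
\begin{equation}\label{growth}
h(\lambda)\ge c_1(n+m)-c_2
\end{equation}
with $c_1>0$ and $c_2$ independent of $\lambda$. In particular the
number
$$
W:=\#\{\lambda\in R_D : h(\lambda)<0\}
$$
is finite.

\begin{lemma}\label{leading}
Suppose that $D$ is admissible and that $h$ does not vanish on $R_D$.
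Then there is a Galois invariant $\rho\in\Lambda$ with
$\rho\equiv W\cdot(1,1,1)\pmod2$ such that
$\Psi_D(A)=(-1)^Wq^\rho$ modulo squares in $K_v^*$.
\end{lemma}

\begin{proof}
The canonical $2$--form on $\Hom(M,\mathbb G_m)$ is Galois invariant
up to sign. So $\Psi_D(A)$ is represented by the Fourier series of
$\Psi_D$ evaluated at the periods. By~\eqref{growth}, we may evaluate
the product~\eqref{expansion} instead. Rewrite each factor with
$h(\lambda)<0$ as $-q^\lambda(1-q^{-\lambda})$. This gives
$$
\Psi_D=(-1)^Wq^\rho\,(1+\text{terms }q^\mu\text{ with }h(\mu)>0),
\qquad
\rho=(e,0,0)+\sum_{\lambda\in R_D,\ h(\lambda)<0}\lambda .
$$
Thus $\rho$ is the unique exponent in the Fourier series at which $h$
is least. The Fourier coefficients are invariant under $\GL(M)$, and
the Galois group preserves $h$, so $\rho$ is invariant and
$q^\rho\in K_v^*$. The last factor is then a unit of $K_v$ congruent
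to $1$, hence a square. The congruence for $\rho$ follows
from~\eqref{allodd}, since $e$ is even.
\end{proof}

Let $\eta$ be the unramified quadratic character given by the sign of
the Galois action on the three nonzero elements of $M/2M$. Choose a
unit $\nu\in K_v^*$ such that the Galois group acts on $\sqrt\nu$ by
$\eta$.

\begin{lemma}\label{delta}
If $\rho\in\Lambda$ is Galois invariant and
$\rho\equiv(1,1,1)\pmod2$, then $\delta=\nu q^\rho$ modulo squares in
$K_v^*$.
\end{lemma}

\begin{proof}
Choose a homomorphism $s\colon\Lambda\to(K_v^{\sep})^*$ with
$s(\lambda)^2=q^\lambda$. For $x\in M$, the map $y\mapsto s(xy)$ is a
$2$--torsion point of $A$. These points give a decomposition into
Lagrangian subspaces
$$
A[2]=\Hom(M,\pm1)\oplus M/2M .
$$
A Galois element $\sigma$ acts as the product of its natural action on
the two summands and the unipotent element attached to the symmetric
form
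$$
\beta_\sigma\colon\Lambda\to\{\pm1\},\qquad
\beta_\sigma(\lambda)=\sigma(s(\sigma^{-1}\lambda))/s(\lambda).
$$

The first factor has sign $\eta(\sigma)$. To see this it is enough to
consider the element exchanging $x_1$ with $x_2$, and the dual basis
vector $x_1^*$ with $x_2^*$. It is the product of the three
transvections along $x_1+x_2$, along $x_1^*+x_2^*$, and along their
sum, so it has sign $-1$.

The second factor has sign $\beta_\sigma(1,1,1)$. Indeed, the
unipotent group is generated by three transvections, whose forms are
given by evaluating $\lambda$ at the three nonzero points of $\F_2^2$,
and $x_1^2+x_1x_2+x_2^2$ is nonzero at each of these points. Finally,
$\beta_\sigma(1,1,1)=\beta_\sigma(\rho)=\sigma(s(\rho))/s(\rho)$,
which is the action of $\sigma$ on a square root of $q^\rho$.
\end{proof}

\begin{lemma}\label{walls}
Under the hypotheses of Lemma~\ref{leading}, we have
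$\epsilon_v(D)=(-1)^W$ if $v$ is reflecting, and $\epsilon_v(D)=1$
otherwise.
\end{lemma}

\begin{proof}
If $W$ is even, then $\rho/2$ is an invariant element of $\Lambda$, so
$\Psi_D(A)$ is a square. This always happens when $h_{12}=0$, because
$r\mapsto-r$ then pairs off the vectors counted by $W$.

If $W$ is odd, we are therefore in the situation of~\eqref{gram}, and
Lemmas~\ref{leading} and~\ref{delta} give
$$
\epsilon_v(D)=(-q^\rho,\nu q^\rho)_v=(-q^\rho,\nu)_v
=\eta(\mathrm{Frob}_v)^{h(\rho)}.
$$
The nonzero elements of $M/2M$ correspond to the pairs of edges. So
$\eta(\mathrm{Frob}_v)=-1$ exactly when Frobenius fixes one edge and
exchanges the other two. In that case
$h(\rho)\equiv b_1+b_2+3b_3\equiv b_3\pmod2$. The symbol is thus $-1$
exactly when $v$ is reflecting.
\end{proof}

It remains to find the parity of $W$. For a reflecting place with
thicknesses $b_1=b_2$ and $b_3$, define the \emph{slope}
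$y_v:=1+2b_3/b_1$. For real $y>1$ put
$$
N_y(D):=\#\{d>0 : d\mid D,\ 1<d^2/D<y\}.
$$

\begin{proposition}\label{ranktwo}
Let $A$ have purely toric reduction at $v$. For sufficiently divisible
$D$, we have $\epsilon_v(D)=(-1)^{N_{y_v}(D)}$ if $v$ is reflecting,
and $\epsilon_v(D)=1$ otherwise.
\end{proposition}

\begin{proof}
The form $r^2-4nm$ is positive definite on the rank two lattice
$\ker h$, because $h$ does not vanish on a nonzero semidefinite form.
It is therefore anisotropic modulo some prime $\ell\nmid2p$, and it
represents no squarefree multiple of $\ell$. So Lemma~\ref{walls}
applies whenever $\ell\mid D$. We also require $D$ to be divisible by
a fixed prime congruent to $3\bmod4$ and different from $p$, so that
$D$ is not a sum of two squares. We must show that
$W\equiv N_{y_v}(D)\pmod 2$ when $v$ is reflecting. In that case
$$
h(n,r,m)=(b_1+b_3)(n+m)+b_3r .
$$

Consider first the vectors of $R_D$ with $n<0$. The involutions
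$(n,r,m)\mapsto(n,-r,m)$ and $(n,r,m)\mapsto(-m,r,-n)$ generate a
group of order four acting on them. The action is free, since $r$ is
odd and $D\ne r^2+4m^2$. The product of the two involutions changes
the sign of $h$. Hence each orbit contributes exactly $2$ to $W$.

On the vectors with $n>0$, exchanging $n$ and $m$ preserves $h$. So
$W$ is congruent modulo $2$ to the number of $(n,r,n)\in R_D$ with
$h<0$, and any such vector has $r<0$. Setting $d=|r|+2n$ and
$d'=|r|-2n$ gives a bijection from the vectors $(n,r,n)\in R_D$ with
$r<0$ to the factorizations $D=dd'$ with $d>d'>0$; it is onto because
$d\equiv d'\pmod4$ for every such factorization. The inequality $h<0$
becomes $(b_1+b_3)(d-d')<b_3(d+d')$, which says that $d/d'<y_v$. Since
$d/d'=d^2/D$, the count is $N_{y_v}(D)$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{Choice of the discriminant}

Following an idea of Elkies~\cite{e2}, we use two large primes with a
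prescribed ratio.

\begin{lemma}\label{choice}
Let $N$ be a squarefree positive integer prime to $2p$, and let $Y$ be
a nonempty finite set of real numbers greater than $1$. There is an
admissible multiple $D$ of $N$ for which $\sum_{y\in Y}N_y(D)=1$.
\end{lemma}

\begin{proof}
Let $y_1$ be the largest element of $Y$. Choose $y_0<y_1$ exceeding
$1$, $y_1/9$, and all other elements of $Y$. Let $\ell_1$ be a large
prime. By the prime number theorem for progressions modulo $8$, there
is a prime $\ell_2$ such that $D:=N\ell_1\ell_2$ is admissible and
$z:=\ell_2/(N\ell_1)$ lies in $(y_0,y_1)$.

The divisors of $D$ are $c$, $c\ell_1$, $c\ell_2$ and $c\ell_1\ell_2$,
where $c\mid N$. For the first two kinds $d^2/D<1$. For the last kind
$d^2/D>y_1$, once $\ell_1$ is large. For $d=c\ell_2$ we have
$d^2/D=c^2z$, which exceeds $y_1$ unless $c=1$, as $c$ is odd. Hence
$N_{y_1}(D)=1$, and $N_y(D)=0$ for the other $y\in Y$.
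\end{proof}

\subsection{Proof of the theorem}

If the number of reflecting places is odd, then some slope occurs an
odd number of times. So Theorem~\ref{main} is a special case of the
following.

\begin{theorem}\label{slopes}
Suppose that $X$ is semistable up to twist, that
$\End(A_{\overline K})=\Z$, and that some real number is the slope of
an odd number of reflecting places. Then $a_v=0$ for infinitely many
places $v$.
\end{theorem}

\begin{proof}
Let $Y$ be the set of slopes occurring an odd number of times. Let
$\Sigma$ be any finite set of places containing those where $X$ has
bad reduction. We find a place $v\notin\Sigma$ with $a_v=0$.

At each $v\in\Sigma$, one of Propositions~\ref{good}, \ref{rankone}
and~\ref{ranktwo} applies to a quadratic twist of $A$. Hence there is
a squarefree $N$, prime to $2p$, such that
$$
\prod_{v\in\Sigma}\epsilon_v(D)=(-1)^{\sum_{y\in Y}N_y(D)}
$$
for every admissible multiple $D$ of $N$. Choose $D$ as in
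Lemma~\ref{choice}, so that this product is $-1$.
By~\eqref{reciprocity}, we have $\epsilon_v(D)=-1$ for some
$v\notin\Sigma$. The second assertion of Proposition~\ref{good} now
shows that $a_v=0$.
\end{proof}

\subsection{Proof of the corollary}

We will use another theorem of Zarhin~\cite{z2}: if a separable sextic
in characteristic not $2$ has Galois group $S_6$, then the Jacobian of
$y^2=f$ is supersingular or has geometric endomorphism ring $\Z$. A
Jacobian with a toric place is not supersingular.

For a place $v$ of $k(t)$, let $f_v$ be the reduction of $f$, or of
$t^{-2n}f$ if $v=\infty$. Let $Z\subset\mathbb A^7$ be the closed set
of sextic forms which, over the algebraic closure, have a root of
multiplicity at least three or are squares. It has codimension two. If
$f_v\notin Z$, then $y^2=f_v$ is a geometrically irreducible curve
with at most nodes, so the reduction is stable and $v$ is not
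reflecting.

Fix a cubic form $g$ over $k$ which is the product of a linear form
and an irreducible quadratic form, and a sextic form $g_1$ prime to
$g$. Fix also three finite places of large degree. We impose the
following conditions on $f$.
\begin{enumerate}
\item $f\equiv g^2+tg_1\pmod{t^2}$.
\item At the three fixed places, $f_v$ is separable, with
factorization types $(6)$, $(5,1)$ and $(2,1,1,1,1)$ respectively.
\item At every other place, $f_v\notin Z$.
\end{enumerate}
By (1), the place $t=0$ is reflecting, with all thicknesses equal to
$1$. By (2), the Galois group of $f$ is $S_6$. By (2) and (3), the
curve is semistable and has no other reflecting place. Thus
Theorem~\ref{main} applies.

For large $n$, the conditions at any finite set of places, including
$\infty$, are independent. Condition (3) fails at $v$ with probability
$\#Z(k_v)/(\#k_v)^7$, which is less than $1$ and is
$O((\#k_v)^{-2})$. The product of all the local densities is therefore
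positive. Finally, $Z$ lies in the common zero set of two coprime
polynomials. By Poonen~\cite[Lemma 5.1]{poonen}, the upper density of
the $f$ with $f_v\in Z$ for some $v$ of degree greater than $d$ tends
to $0$ as $d\to\infty$. So the proportion of $f$ satisfying (1)--(3)
tends to this positive product. \qed

\section{Comparisons and examples}\label{examples}

\subsection{Relationship to earlier work}

The plan of the proof is that of Elkies~\cite{e1,e2}: evaluate a
function with special zeros at the given point, control its quadratic
characters at a finite set of places, and let reciprocity supply a new
place. In his work and in~\cite{bg,lmpt,chen}, the moduli space is a
curve, the zeros are CM points, and the character comes from the CM
field. Our moduli space has dimension three, and the character is the
sign of the action on $A[2]$. It does not vary with $D$, so the old
places cannot be made to split. They are removed by
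Proposition~\ref{finite} and Lemma~\ref{theta} instead.

Charles~\cite{charles} introduced a different method, based on the
size of intersection numbers. It was developed for K3 surfaces over
number fields in~\cite{sstt} and for abelian surfaces over function
fields by Maulik, Shankar and Tang~\cite{mst}. The description of
local multiplicities by the lattices $L_n$ is the one used in those
papers. Proposition~\ref{finite} is close in spirit to the decay
lemmas of~\cite{mst} and to Jiang's work on $p$--adic
monodromy~\cite{jiang}. That method produces reductions having a
special endomorphism of suitable discriminant, for instance reductions
isogenous to a product of two elliptic curves. The condition $a_v=0$
is more restrictive. It makes the characteristic polynomial of
Frobenius even, so that the reduction is geometrically isogenous to
the square of a single elliptic curve.

\subsection{Pencils through a square}

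Let $g$ and $g_1$ be as in the proof of the corollary, and consider
the pencil
$$
y^2=g^2+tg_1 .
$$
Suppose that the discriminant of the right side is $t^3$ times a
squarefree polynomial of degree $7$. Then the singular fibres away
from $t=0$ and $t=\infty$ have one node each, and the twist by $t$ has
good reduction at $\infty$. The geometric Galois group of the sextic
is transitive. It is generated by transpositions, since the
ramification is tame and the inertia groups away from $t=0$ are
generated by transpositions. So it is $S_6$. The only reflecting place
is $t=0$, and Theorem~\ref{main} applies.

At $t=0$ the slope is $3$, and $h(n,r,m)=2n+r+2m$ is odd on $R_D$. So
Lemma~\ref{walls} holds for every admissible $D$. Listing the vectors
with $h<0$ gives the following values, for those $D$ that are prime to
$p$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$D$ & $e$ & $W$ & $\rho$ & $\epsilon_0(D)$\\ \hline
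$5$ & $2$ & $1$ & $(1,-1,1)$ & $-1$\\
$13$ & $10$ & $3$ & $(3,-3,3)$ & $-1$\\
$21$ & $20$ & $5$ & $(5,-5,5)$ & $-1$\\
$69$ & $120$ & $12$ & $(18,-18,18)$ & $+1$
\end{tabular}
\end{center}
For $D=21$, for example, the five vectors are $(-5,\pm1,1)$,
$(-3,\pm3,1)$ and $(1,-5,1)$. In every row $\rho$ is invariant under
the automorphisms of the dual graph, as it must be. The last two
discriminants are not sums of two squares, and they illustrate
Proposition~\ref{ranktwo}: we have $N_3(21)=1$ because $7/3<3$, and
$N_3(69)=0$ because $23/3>3$.

\section{Further directions}\label{further}

The assumption of semistability is not needed at places where $\delta$
is a square, since the symbol is trivial there. At other additive
places, $\epsilon_v(D)$ can involve the quadratic character of a value
of $\Psi_D$ at a point over a finite field. We do not know how to
control this as $D$ varies.

The parity condition is a more serious restriction. If every slope
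occurs an even number of times, the product of the symbols over any
fixed finite set of places containing the bad ones is $1$ for
sufficiently divisible $D$, and our argument yields no new place. We
expect the conclusion of Theorem~\ref{main} to hold whenever the
Galois image permits it, but we cannot prove this.

Finally, one would like the same theorem over number fields. The
obstacle is Proposition~\ref{finite}. In mixed characteristic, the
$p$--divisible group at a supersingular prime can have symmetric
endomorphisms that do not come from the abelian surface. Infinitely
many of the lattices $L_n$ then contribute, and Lemma~\ref{theta}
cannot be applied to all of them at once.

\begin{thebibliography}{99}

\bibitem{bg} S. Baba and H. Granath, Primes of superspecial reduction
for QM abelian surfaces, \emph{Bull. Lond. Math. Soc.} \textbf{40}
(2008), 311--318.

\bibitem{borcherds} R. Borcherds, Automorphic forms on
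$O_{s+2,2}(\mathbb R)$ and infinite products, \emph{Invent. Math.}
\textbf{120} (1995), 161--213.

\bibitem{charles} F. Charles, Exceptional isogenies between reductions
of pairs of elliptic curves, \emph{Duke Math. J.} \textbf{167} (2018),
2039--2072.

\bibitem{chen} F. Chen, Infinitely many supersingular primes for
abelian varieties parametrized by Shimura curves, arXiv:2612.35850.

\bibitem{cdss} A. C. Cojocaru, R. Davis, A. Silverberg and K. Stange,
Arithmetic properties of the Frobenius traces defined by a rational
abelian variety, \emph{Int. Math. Res. Not.} (2017), 3557--3602.

\bibitem{crew} R. Crew, $F$--isocrystals and their monodromy groups,
\emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{25} (1992), 429--464.

\bibitem{da1} M. D'Addezio, The monodromy groups of lisse sheaves and
overconvergent $F$--isocrystals, \emph{Selecta Math.} \textbf{26}
(2020), article 45.

\bibitem{da2} M. D'Addezio, Parabolicity conjecture of
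$F$--isocrystals, \emph{Ann. of Math.} \textbf{198} (2023), 619--656.

\bibitem{ez} M. Eichler and D. Zagier, \emph{The Theory of Jacobi
Forms}, Birkh\"auser, 1985.

\bibitem{e1} N. Elkies, The existence of infinitely many supersingular
primes for every elliptic curve over $\Q$, \emph{Invent. Math.}
\textbf{89} (1987), 561--567.

\bibitem{e2} N. Elkies, Supersingular primes for elliptic curves over
real number fields, \emph{Compositio Math.} \textbf{72} (1989),
165--172.

\bibitem{fc} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian
Varieties}, Springer, 1990.

\bibitem{gn} V. Gritsenko and V. Nikulin, Automorphic forms and
Lorentzian Kac--Moody algebras, II, \emph{Internat. J. Math.}
\textbf{9} (1998), 201--275.

\bibitem{gpy} V. Gritsenko, C. Poor and D. Yuen, Borcherds products
everywhere, \emph{J. Number Theory} \textbf{148} (2015), 164--195.

\bibitem{jiang} R. Jiang, $p$--adic monodromy and mod $p$ unlikely
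intersections, II, arXiv:2512.00687.

\bibitem{katz} N. Katz, Lang--Trotter revisited, \emph{Bull. Amer.
Math. Soc.} \textbf{46} (2009), 413--457.

\bibitem{lt} S. Lang and H. Trotter, \emph{Frobenius Distributions in
$\GL_2$--Extensions}, Lecture Notes in Math. \textbf{504}, Springer,
1976.

\bibitem{lmpt} W. Li, E. Mantovan, R. Pries and Y. Tang, Infinitely
many primes of basic reduction for some abelian fourfolds,
arXiv:2511.05322.

\bibitem{mst} D. Maulik, A. N. Shankar and Y. Tang, Reductions of
abelian surfaces over global function fields, \emph{Compos. Math.}
\textbf{158} (2022), 893--950.

\bibitem{poonen} B. Poonen, Squarefree values of multivariable
polynomials, \emph{Duke Math. J.} \textbf{118} (2003), 353--373.

\bibitem{serre} J.-P. Serre, Divisibilit\'e de certaines fonctions
arithm\'etiques, \emph{Enseign. Math.} \textbf{22} (1976), 227--260.

\bibitem{sstt} A. N. Shankar, A. Shankar, Y. Tang and S. Tayou,
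Exceptional jumps of Picard ranks of reductions of K3 surfaces over
number fields, \emph{Forum Math. Pi} \textbf{10} (2022), e21.

\bibitem{z1} Yu. Zarhin, Abelian varieties in characteristic $p$,
\emph{Mat. Zametki} \textbf{19} (1976), 393--400.

\bibitem{z2} Yu. Zarhin, Hyperelliptic Jacobians without complex
multiplication, \emph{Math. Res. Lett.} \textbf{7} (2000), 123--132.

\end{thebibliography}
\end{document}
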